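\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\mathbf{n}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Stationary Boltzmann equation with critical $L^2$ data]{Stationary solutions to the Boltzmann equation with critical $L^2$ data at every Knudsen number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the nonlinear stationary Boltzmann equation for hard spheres in a bounded $C^2$ domain of $\R^3$ with incoming data that are only square integrable, which is the scaling critical condition. For every Knudsen number $\e>0$, a solution exists if the data lie within $\delta\e$ of a Maxwellian in $L^2$, where $\delta$ depends only on the domain. It is unique among small solutions if the smallness holds with an arbitrarily weak power weight in velocity. As $\e\to0$, boundary velocities and temperatures of any size in $L^2$ are allowed, and the solutions converge strongly in $L^3$ to very weak Navier--Stokes--Fourier flows. The key point is that transport gains exactly the integrability that collision consumes, so no $L^\infty$ estimate is needed.
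\end{abstract}

\section{Introduction}

A gas driven through its boundary can settle in a steady state out of equilibrium, and the Boltzmann equation should describe this state from the free molecular regime to the fluid regime. Near a Maxwellian, stationary solutions were constructed by Guiraud \cite{G1,G2} in convex domains and by Esposito, Guo, Kim, and Marra \cite{EGKM1} in general ones; see also \cite{DHWZ,CHK}. Their Navier--Stokes--Fourier limit was obtained for small regular data in \cite{EGKM2} for diffuse reflection, by Ouyang and Wu \cite{OW} for incoming data, and by Dong, Ni, and Zhang \cite{DNZ} in exterior domains. For large data, Arkeryd and Nouri \cite{AN} found $L^1$ solutions after removing the collisions that involve small velocities.

The linearized problem is naturally posed in $L^2$. In contrast, the nonlinear results near equilibrium just quoted all rest on a weighted $L^\infty$ estimate, usually obtained by the $L^2$--$L^\infty$ method of Guo \cite{Guo}, and they require pointwise smallness of the data. Regularity theory passes through $L^\infty$ as well. For the linearized equation, Chen \cite{Chen} proved that $L^2$ solutions with H\"older data are bounded and locally H\"older continuous. For the nonlinear equation, Chen and Kim \cite{CK} proved $C^{1,\beta}$ estimates away from the grazing set for small bounded solutions.

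Our goal is to show that, in three dimensions, the nonlinear problem closes at the level of the $L^2$ norm of the data, uniformly in the Knudsen number. We first fix the setting.

Let $\Omega\subset\R^3$ be a bounded, connected $C^2$ domain, convex or not, with outer normal $\n$. Let $\Gamma_\pm=\{(x,v)\in\partial\Omega\times\R^3:\pm v\cdot\n>0\}$. We consider
\begin{equation}\label{BE}
\e\,v\cdot\nabla F=Q^+(F,F)-\nu_FF\quad\text{in }\Omega\times\R^3,\qquad F|_{\Gamma_-}=F_b\ge0,
\end{equation}
for the hard sphere gas:
\[
Q^+(F,F)=\int_{\R^3}\!\int_{S^2}F(v')F(v_*')\,|(v-v_*)\cdot\omega|\,d\omega\,dv_*,\qquad
\nu_F=2\pi\int_{\R^3}|v-v_*|F(v_*)\,dv_*,
\]
where $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$, and write $F=M+\sqrt Mf$ and $F_b=M+\sqrt Mg$. For $0<\beta\le\frac12$ put
\[
J_\beta(f,h)=\int_{\R^3}\!\int_{S^2}M^\beta(v_*)f(v')h(v_*')\,|(v-v_*)\cdot\omega|\,d\omega\,dv_*.
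\]
With $J=J_{1/2}$, $\nu=\nu_M$, $\mu(f)=\nu_{\sqrt Mf}$, and $Kf=2J(f,\sqrt M)-\mu(f)\sqrt M$, the equation takes the equivalent forms
\begin{equation}\label{forms}
\e\,v\cdot\nabla f+\nu_Ff=Kf+J(f,f),\qquad \e\,v\cdot\nabla f+Lf=\N(f),
\end{equation}
where $L=\nu-K$ and $\N(f)=J(f,f)-\mu(f)f$.

We use the following classical facts \cite{Grad,Caf1,Caf2,BGL}. Let $\lv=(1+|v|^2)^{1/2}$, let $\la\cdot,\cdot\ra$ be the $L^2_v$ pairing, and set $|f|_\nu=\|\nu^{1/2}f\|_{L^2_v}$ and $|f|_{1/\nu}=\|\nu^{-1/2}f\|_{L^2_v}$. The function $\nu$ is comparable to $\lv$. The operator $L$ is symmetric, and we write the orthogonal projection on its kernel as
\[
Pf=\Big(u\cdot v+\theta\,\frac{|v|^2-5}2+p\Big)\sqrt M,\qquad f^\perp=f-Pf.
\]
Then $\la Lf,f\ra\ge c_0|f^\perp|_\nu^2$ with $c_0>0$, and $P\N(f)=0$. For $f\in\ker L$ one has $\N(f)=\frac12L(f^2/\sqrt M)$. The kernel $k$ of $K$ satisfies
\begin{equation}\label{kernel}
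\int_{\R^3}k(v,v_*)^2\,\nu(v)^{-1}dv\le C\la v_*\ra^{-2},
\end{equation}
by Grad's pointwise bound and Caflisch's integral estimate, both recalled in \cite[Section 1]{Chen}. Finally, let $A=(v\otimes v-\frac13|v|^2\mathrm{Id})\sqrt M$ and $B=\frac12(|v|^2-5)v\sqrt M$. The functions $\hat A=L^{-1}A$ and $\hat B=L^{-1}B$ decay faster than any power of $|v|$, and for some $\mu_0,\kappa_0>0$,
\begin{equation}\label{burnett}
\la A_{kl},\hat A_{ij}\ra=\mu_0(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}),\quad
\la B_k,\hat B_i\ra=\kappa_0\delta_{ik},\quad \la A,\hat B\ra=\la B,\hat A\ra=0.
\end{equation}

Fix any $0<\alpha\le\frac1{40}$ and let $w(v)=\max(|v|,|v|^{-1})^\alpha$. Our norms are
\begin{gather*}
\|g\|_\pm^2=\int_{\Gamma_\pm}g^2\,|v\cdot\n|\,dS\,dv,\qquad m(f)=\int_{\R^3}\lv^{-4}|f|\,dv,\\
|f|_Z=\|w^{-2}f\|_{L^{3/2}_v},\qquad |q|_{Z'}=\|w^2q\|_{L^3_v}.
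\end{gather*}
In mixed norms such as $L^3Z$ or $L^aL^b$, the outer norm is in $x$. By a \emph{solution} of \eqref{BE} we mean a function $F\ge0$ with $f\in L^3Z$ such that, almost everywhere,
\begin{equation}\label{mild}
F(x,v)=F_b(x-\tau_-v,v)+\frac1\e\int_0^{\tau_-}\big(Q^+(F,F)-\nu_FF\big)(x-tv,v)\,dt,
\end{equation}
where $\tau_-(x,v)$ is the backward exit time. By Lemma \ref{gain} below, the gain and loss terms of a solution are separately integrable against every polynomial in $v$. No renormalization is involved, and mass, momentum, and energy are locally conserved.

Our main result is the following.

\begin{thm}\label{main}
There are $\delta_0,C_0,C>0$, depending only on $\Omega$ and $\alpha$, such that the following holds for every $\e\in(0,\infty)$.
\begin{enumerate}
\item[(i)] If $F_b\ge0$ and $\|g\|_-\le\delta_0\e$, then \eqref{BE} has a solution with
\[
\|f\|_{L^3Z}+\|f\|_+\le C_0\|g\|_-.
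\]
\item[(ii)] Let $F_1,F_2$ be solutions with $\|f_i\|_{L^3Z}\le C_0\delta_0\e$, and let $\|wg_2\|_-\le\delta_0\e$. Then
\[
\|m(f_1-f_2)\|_{L^2(\Omega)}\le C\|g_1-g_2\|_-.
\]
In particular, if $\|wg\|_-\le\delta_0\e$, the solution in {\rm(i)} is the only one with $\|f\|_{L^3Z}\le C_0\delta_0\e$.
\end{enumerate}
\end{thm}

In the fluid regime, $\delta_0$ can be dispensed with. For $u_b,\theta_b\in L^2(\partial\Omega)$, a pair $(u,\theta)\in L^3(\Omega)$ is a \emph{very weak solution} of
\begin{equation}\label{NSF}
u\cdot\nabla u+\nabla\pi=\mu_0\Delta u,\quad\dv u=0,\quad\tfrac52u\cdot\nabla\theta=\kappa_0\Delta\theta,\quad(u,\theta)|_{\partial\Omega}=(u_b,\theta_b)
\end{equation}
if, for all $U,\Theta\in W^{2,3/2}\cap W_0^{1,3/2}$ with $\dv U=0$ and all $\Pi\in W^{1,3/2}$,
\begin{multline}\label{veryweak}
\int_\Omega u\cdot(\nabla\Pi-\mu_0\Delta U)-\kappa_0\theta\Delta\Theta
=\int_\Omega u\otimes u:\nabla U+\tfrac52\theta u\cdot\nabla\Theta\\
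-\int_{\partial\Omega}u_b\cdot(\mu_0\partial_\n U-\Pi\n)+\kappa_0\theta_b\partial_\n\Theta.
\end{multline}

\begin{thm}\label{fluid}
Let $u_b,\theta_b\in L^2(\partial\Omega)$ be of any size, with $u_b$ having zero flux through each component of $\partial\Omega$. Put $g_0=(u_b\cdot v+\theta_b\frac{|v|^2-5}2)\sqrt M$. Suppose $F_b=M+\e\sqrt Mg_\e\ge0$ and $\|g_\e-g_0\|_-\to0$ as $\e\to0$. Then, for all small $\e$, \eqref{BE} has a solution $M+\e\sqrt M\varphi_\e$. These solutions can be chosen so that every sequence $\e\to0$ has a subsequence along which
\[
\varphi_\e\to\Big(u\cdot v+\theta\,\frac{|v|^2-5}2\Big)\sqrt M\quad\text{strongly in }L^3Z,
\]
where $(u,\theta)$ is a very weak solution of \eqref{NSF}.
\end{thm}

Every such $(u_b,\theta_b)$ is covered, since one may take $F_b=(M+\e\sqrt Mg_0)_+$. Boundedness now becomes a regularity statement, and it needs no smallness.

\begin{thm}\label{bounded}
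Let $\e>0$ and let $F$ be any solution of \eqref{BE} with $F_b\le C\sqrt M$. Then $F\le C_\beta(1+|v|^{-1})M^\beta$ for every $\beta<\frac12$, where $C_\beta$ depends on $F$. If in addition $F_b\ge c>0$ for $1\le|v|\le2$, then $F\le C_\beta M^\beta$.
\end{thm}

Notice that $\|g\|_-$ is exactly the norm of the linear energy estimate. It is also critical at both scales of the problem. The dilation $F\mapsto\lambda F(\lambda x,v)$ preserves \eqref{BE}, the dilation $u\mapsto\lambda u(\lambda x)$ preserves the Navier--Stokes equations, and both preserve $L^2$ norms on the boundary and $L^3$ norms in the domain. The ratio $\|g\|_-/\e$ is a Reynolds number. Thus Theorem \ref{main} treats small Reynolds number at all Knudsen numbers, and Theorem \ref{fluid} treats all Reynolds numbers at small Knudsen number. The data may be unbounded and may vanish on open sets. The second theorem is the kinetic counterpart of the theory of very weak flows with $L^2$ boundary values \cite{MP,Kim}. We make no claim about large data at a fixed Knudsen number, or about uniqueness without the weight $w$.

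The proof has three steps. First, a function that is constant along trajectories and square integrable on $\Gamma_-$ lies in $L^3Z$, by the endpoint X-ray estimate of Drury and Christ. The gain term maps $L^3Z\times L^3Z$ into the dual space $L^{3/2}Z'$. Second, the loss term has no such bound. We use the coercivity of $L$ where $|f|_Z$ is small, and only the sign of $\nu_F$ on the remaining set, which has small measure. Third, we estimate $Pf$ in $L^2+L^3$ by duality with a Stokes problem. All constants are invariant under dilations of the domain, so the collision frequency itself can serve as the homotopy parameter in the existence proof.

Readers who know the Cauchy problem near vacuum will recognize an analogy in the first step. Kinetic Strichartz estimates were applied to the gain term by Ars\'enio \cite{Ars} and He and Jiang \cite{HJ}. Critical results that handle the loss term through its sign are due to Chen, Denlinger, and Pavlovi\'c \cite{CDP} and to Chen, Shen, and Zhang \cite{CSZ}. These works use a comparison with the gain-only equation, which is unavailable near a Maxwellian in an optically thick domain. Elliptic test functions for $Pf$ go back to \cite{EGKM1}, and Stokes test functions are used in \cite{OW}. The role of $L^3$ at large scales is emphasized in \cite{DNZ}, where an $L^\infty$ bound still controls the nonlinearity.

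Section \ref{S2} contains the estimates for transport and collision, and Section \ref{S3} the a priori estimate. The two parts of Theorem \ref{main} are proved in Sections \ref{S4} and \ref{S5}. We take the fluid limit in Section \ref{S6} and turn to boundedness in Section \ref{S7}.

\section{Gaining integrability from transport and collision}\label{S2}

In this section and the next, $D=R\Omega$ with $R>0$ arbitrary, and the constants in $\ls$ do not depend on $R$. Sources are extended by zero outside $D$. H\"older's inequality gives
\begin{equation}\label{elem}
\begin{gathered}
|\mu(f)|\ls\nu\,m(f),\qquad |Pf|_\nu\ls m(f)\ls m(\nu f)\ls|f|_Z\ls\||v|^{1/2}f\|_{L^2_v}\ls|f|_\nu,\\
|wq|_{1/\nu}+|q/\nu|_Z\ls|q|_{Z'}.
\end{gathered}
\end{equation}

Call $\Phi(x,v)$ \emph{free} if it is constant along each line $t\mapsto(x+tv,v)$ in $\R^3\times\R^3$, and put
\[
[\Phi]_p^p=\int_{\R^3}\int_{v^\perp}|\Phi(y,v)|^p\,|v|\,dy\,dv,\qquad \X q(x,v)=\int_\R|q(x+tv,v)|\,dt.
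\]
Almost every line meets $D$ in finitely many segments and crosses $\partial D$ transversally. Let $g^\sharp$ be the free function equal to the maximum of $|g|$ over the entry points of the line. By the area formula, $[g^\sharp]_2\le\|g\|_-$.

\begin{lem}\label{xray}
Let $s>0$. For free $\Phi$ and $\frac43\le p<\infty$,
\begin{equation}\label{X1}
\|w^{-s}\Phi\|_{L^{3p/2}L^{3p/4}}\ls[\Phi]_p.
\end{equation}
For $(p,a,b)=(\frac43,\frac65,\frac32)$, $(2,\frac32,3)$, $(\frac83,\frac{12}7,6)$, and $(4,2,\infty)$,
\begin{equation}\label{X2}
[\X q]_p\ls\|w^sq\|_{L^aL^b}.
\end{equation}
In particular, $\|\Phi\|_{L^3Z}\ls[\Phi]_2$ and $[w\X q]_2\ls\|q\|_{L^{3/2}Z'}$.
\end{lem}

\begin{proof}
The X-ray transform is bounded from $L^2(\R^3)$ to $L^4$ of the space of lines, with the measure $dy\,d\omega$, $\omega\in S^2$, $y\in\omega^\perp$ \cite{Drury,Christ}. We apply its adjoint to $|\Phi(\cdot,r\omega)|$ for each speed $r$ and obtain
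\[
\|w^{-s}\Phi\|_{L^2L^1}\ls\int_0^\infty w^{-s}r^2\|\Phi(y,r\omega)\|_{L^{4/3}(dy\,d\omega)}\,dr\le\Big(\int_0^\infty w^{-4s}\frac{dr}r\Big)^{1/4}[\Phi]_{4/3}.
\]
This is \eqref{X1} for $p=\frac43$. The general case follows by applying it to $|\Phi|^{3p/4}$. Since $\iint|q|\Phi\,dx\,dv=[\Phi\X q]_1$ for free $\Phi\ge0$, \eqref{X2} is the dual of \eqref{X1}.
\end{proof}

Next we estimate the gain term. Let $|f|_Y=\|\lv^{-1}f\|_{L^1_v}$.

\begin{lem}\label{gain}
For $0<\beta\le\frac12$, the form $J_\beta$ is symmetric and
\begin{align}
|J_\beta(f,h)|_{Z'}&\ls|f|_Z|h|_Z,\label{J1}\\
\|\lv^{-1}w^2J_\beta(f,h)\|_{L^{3/2}_v}&\ls|f|_Y|h|_Z,\label{J2}\\
\|w^2J_\beta(f,h)\|_{L^6_v}&\ls\|f\|_{L^2_v}|h|_Z,\label{J3}\\
\|J_\beta(f,h)\|_{L^\infty_v}&\ls\|f\|_{L^2_v}\|h\|_{L^2_v}.\label{J4}
\end{align}
Moreover, $|Kf|_{Z'}\ls|f|_Z$ and $\|\lv^{-1}w^2Kf\|_{L^{3/2}_v}+|Kf|_{1/\nu}\ls|f|_Y$.
\end{lem}

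\begin{proof}
Write $(v_1,v_2,v_3)=(v',v_*',v)=(v_*+a,\,v_*+b,\,v_*+a+b)$ and $\ell=|a+b|$. In Carleman's variables,
\[
\la J_\beta(f_1,f_2),f_3\ra=2\iiint f_1(v_1)f_2(v_2)f_3(v_3)\,M^\beta(v_*)\,\delta(a\cdot b)\,da\,db\,dv_*,
\]
which shows the symmetry. Fix the two velocities $v_j$ with $j\ne i$. Then $v_*$ runs over a surface $\Sigma_i$, with a measure $d\Sigma_i$. For $i=1,2$ it is a plane, with $d\Sigma_1=dS/|a|$ and $d\Sigma_2=dS/|b|$. For $i=3$ it is a sphere of diameter $\ell$, with $d\Sigma_3=dS/\ell$. On $\Sigma_i$, each of $|a|,|b|,|v_i|$ is either constant or the distance from $v_*$ to a fixed point. Since $|\Sigma_i\cap B_r|\ls r^2$ for all balls $B_r$,
\begin{equation}\label{surf}
\int_{\Sigma_i}|v_*-y|^{-\gamma}|v_*-y'|^{-\gamma'}M^{\beta/2}dS\ls\min(1,\operatorname{diam}\Sigma_i)^{2-\gamma-\gamma'}
\end{equation}
whenever $\gamma,\gamma'\ge0$ and $\gamma+\gamma'<2$.

Let $t_i\ge0$, $t_1+t_2+t_3=1$, and $1/p_i=1-t_i$. For $f_i\ge0$ we have $f_1f_2f_3=\prod_i(\prod_{j\ne i}f_j^{p_j})^{t_i}$. Suppose $\int W_iM^{\beta/2}d\Sigma_i$ is uniformly bounded for each $i$ with $t_i>0$. Then H\"older's inequality gives
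\[
\iiint W_1^{t_1}W_2^{t_2}W_3^{t_3}\,f_1f_2f_3\,M^{\beta/2}\,\delta(a\cdot b)\ls\prod_i\|f_i\|_{L^{p_i}}.
\]
Put $e_i=\max(1,|v_i|^{-1})$. We have $w(v_i)^2\ls(e_i\la v_*\ra\la\ell\ra)^{1/20}$ and $\la v_1\ra\ls\la v_*\ra^2\la v_3\ra$. Powers of $\la v_*\ra$ are absorbed by the unused factor $M^{\beta/2}$.

For \eqref{J1}, \eqref{J3}, and \eqref{J4}, take $t=(\frac13,\frac13,\frac13)$, $(\frac12,\frac13,\frac16)$, and $(\frac12,\frac12,0)$ respectively, and
\[
W_1=|a||b|^{-t_2/t_1}e_1^{3/10},\qquad W_2=|b||a|^{-t_1/t_2}e_2^{3/10},\qquad W_3=\la\ell\ra e_3^{3/10}.
\]
These weights are admissible by \eqref{surf}, because $\frac32+\frac3{10}<2$. The powers of $|a|$ and $|b|$ cancel in $\prod W_i^{t_i}$. This product is at least $(e_1e_2e_3)^{1/20}\la\ell\ra^{1/6}$ in the first two cases, and at least $1$ in the third. The three estimates follow by duality.

For \eqref{J2}, take $t=(0,\frac13,\frac23)$, $W_2=|b|e_2^{3/10}$, and $W_3=|b|^{-1/2}\la\ell\ra e_3^{3/10}$. The product is $e_2^{1/10}e_3^{1/5}\la\ell\ra^{2/3}$, which suffices. The bounds for $K$ follow from \eqref{J1}, \eqref{J2}, and \eqref{kernel}.
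\end{proof}

Let $\sigma\ge0$ be integrable on almost every segment, and let $Sq$ be the solution of $v\cdot\nabla f+\sigma f=q$ with zero incoming data. Then $|Sq|\le\X q$ and $S\sigma\le1$, and $\int\sigma|Sq|\,dt\le\int|q|\,dt$ on each segment. If $f$ solves this equation with data $g$, multiplying by $f$ on each segment gives
\begin{equation}\label{energy}
\tfrac12\|f\|_+^2+\iint\sigma f^2=\tfrac12\|g\|_-^2+\iint qf.
\end{equation}
All terms are finite if $\|g\|_-<\infty$, $f\in L^3Z$, and $q\in L^{3/2}Z'+\sigma^{1/2}L^2_{x,v}$.

The next lemma allows the damping to vanish on a set of bounded measure.

\begin{lem}\label{transport}
Let $E\subset D$, $|E|\le1$, and $\sigma\ge\nu/2$ on $E^c=D\setminus E$. Suppose
\[
v\cdot\nabla f+\sigma f=q_1+1_{E^c}(q_2+q_3),\qquad f|_{\Gamma_-}=g.
\]
For $j\in\{0,1\}$ let
\[
\mathcal A=\|w^jg\|_-+\|q_1\|_{L^{3/2}Z'}+\|w^jq_2\|_{L^2(E^c;L^2_{1/\nu})}+\|M^{-1/4}q_3\|_{L^3L^\infty}.
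\]
Then $|f|\le\Phi+b$ with $\Phi$ free and $[w^j\Phi]_2+\|\lv^2b\|_{L^3_{x,v}}\ls\mathcal A$. In particular, $\|f\|_{L^3Z}\ls\mathcal A$.
\end{lem}

\begin{proof}
The contributions of $g$ and $q_1$ are at most $g^\sharp+\X q_1$, and Lemma \ref{xray} applies. For $i=2,3$ let $u_i=S(1_{E^c}|q_i|)$ and $h_i=1_{E^c}|q_i|^i\nu^{1-i}$. Jensen's inequality gives $u_i^i\ls Sh_i\le\X h_i$. Hence $u_2\ls(\X h_2)^{1/2}$, which can be put in $\Phi$. Also $\int\sigma u_3^3\,dt\ls\X h_3$, so $1_{E^c}u_3$ can be put in $b$. On $E$ we use
\[
u_3\le\mathcal AM^{1/8}+C\big(\mathcal A^{-1}M^{-1/8}\X h_3\big)^{1/2}.
\]
The first term goes in $b$, because $|E|\le1$, and the second goes in $\Phi$.
\end{proof}

\section{Estimates uniform in the Knudsen number}\label{S3}

The substitution $f(\e x,v)$ turns the problem in $\Omega$ into the problem with Knudsen number one in $D=\Omega/\e$. It multiplies both $\|g\|_-$ and $\|f\|_{L^3Z}$ by $1/\e$.

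We begin with the fluid part. Given $\psi=(\psi_1,\psi_2,\psi_3)\in L^2(D;\R^3\times\R\times\R)$, solve
\[
-\mu_0\Delta U+\nabla\Pi=\psi_1,\quad\dv U=0,\quad-\kappa_0\Delta\Theta=\psi_2,\quad U|_{\partial D}=0,\quad\Theta|_{\partial D}=0,\quad\int_D\Pi=0.
\]
Let $V=\nabla\Delta^{-1}\psi_3$, with the Newtonian potential, and define
\[
\phi=\hat A:\nabla U+\hat B\cdot\nabla\Theta-(\Pi+V\cdot v)\sqrt M.
\]
Put $\mathcal Y=(\nabla U,\nabla\Theta,\Pi,V)$. The $W^{2,q}$ estimates for the Stokes and Laplace operators in $C^2$ domains \cite[Chapter IV]{Galdi}, with the Sobolev and trace inequalities, give
\begin{equation}\label{stokes}
\begin{aligned}
\|\nabla\mathcal Y\|_{L^{3/2}}+\|\mathcal Y\|_{L^3}+\|\mathcal Y\|_{L^2(\partial D)}&\ls\|\psi\|_{L^{3/2}},\\
\|\nabla\mathcal Y\|_{L^2}+\|\mathcal Y\|_{L^6}+\|\mathcal Y\|_{L^4(\partial D)}&\ls\|\psi\|_{L^2}.
\end{aligned}
\end{equation}
Both lines are invariant under dilations, so the constants do not depend on $R$.

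\begin{lem}\label{macro}
Let $f\in L^3Z$ solve $v\cdot\nabla f+Lf=h$ along trajectories, where $Ph=0$, $m(h)\in L^{6/5}(D)$, and $m(v\cdot\n f)\in L^{4/3}(\partial D)$. Then
\begin{equation}\label{dual}
\int_D(u,\theta,p)\cdot\psi=\int_D\la f^\perp,v\cdot\nabla\phi\ra+\int_D\la h,\phi\ra-\int_{\partial D}\la v\cdot\n f,\phi\ra.
\end{equation}
Consequently,
\[
\|Pf\|_{L^2+L^3}\ls\|m(f^\perp)\|_{L^2}+\|m(h)\|_{L^{3/2}+L^{6/5}}+\|m(v\cdot\n f)\|_{(L^2+L^{4/3})(\partial D)}.
\]
\end{lem}

\begin{proof}
The function $\phi_0=(U\cdot v+\Theta\frac{|v|^2-5}2)\sqrt M$ vanishes on $\partial D$, lies in $\ker L$, and satisfies $v\cdot\nabla\phi_0=A:\nabla U+B\cdot\nabla\Theta=L\phi$. We test the equation with $\phi_0+\phi$. Green's formula holds for $C^1$ coefficients and extends to $H^1$ coefficients by density. It gives
\[
-\int_D\la f,v\cdot\nabla\phi\ra=\int_D\la h,\phi\ra-\int_{\partial D}\la v\cdot\n f,\phi\ra.
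\]
Now $v_kPf=\sum_lu_lA_{kl}+\theta B_k+(pv_k+\frac13|v|^2u_k)\sqrt M$. By \eqref{burnett},
\[
\la Pf,v\cdot\nabla\phi\ra=u\cdot(\mu_0\Delta U-\nabla\Pi)+\kappa_0\theta\Delta\Theta-p\dv V=-(u,\theta,p)\cdot\psi.
\]
This proves \eqref{dual}. The estimate follows from \eqref{stokes}, since $L^2+L^3$ is the dual of $L^2\cap L^{3/2}$.
\end{proof}

Our approximate solutions will satisfy
\begin{equation}\label{cut}
\e\,v\cdot\nabla f=\chi(x)\big(-Lf+\N(f)\big),\qquad 0\le\chi\le1,\qquad\chi=1\text{ where }|f|_Z\le1,
\end{equation}
with $F\ge0$ and $f\in L^3Z$. We call these \emph{cut-off solutions}. They include all solutions. Fix a small $\eta\in(0,1)$, depending only on $c_0$ and on the constants in \eqref{elem} and Lemma \ref{gain}. For a cut-off solution in $D$ with $\e=1$, put
\[
z=|f|_Z,\qquad E=\{z>\eta\},\qquad I=\int_D\min(z^3,z^4)\,dx.
\]
On $E^c$ we have $\chi=1$ and $\nu_F\ge\nu/2$.

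\begin{prop}\label{apriori}
Assume $I\le\eta^4$. Let $\bar f=(\bar u\cdot v+\bar\theta\frac{|v|^2-5}2)\sqrt M$, where $\bar y=(\bar u,\bar\theta)$ has $C^1(\overline D)$ norm at most $1$. Set
\[
\mathcal E^2=\|g-\bar f\|_-^2+I+\|\nabla\bar y\|_{L^2}^2+\|\bar y\|_{L^4}^4+\Big|\int_Dp\dv\bar u\Big|,
\]
where $p$ is the pressure of $f$. Then
\begin{align}
\|f-\bar f\|_++\|f^\perp\|_{L^2(E^c;L^2_\nu)}+\|f^\perp\|_{L^2Z}&\ls\mathcal E,\label{A1}\\
\|f-\bar f\|_{L^3Z}&\ls\mathcal E+\|Pf-\bar f\|_{L^2+L^3}.\label{A2}
\end{align}
\end{prop}

\begin{proof}
Observe that $|E|\le1$. Since $K\bar f=\nu\bar f$, the difference $f'=f-\bar f$ solves
\begin{equation}\label{fprime}
v\cdot\nabla f'+\chi\nu_Ff'=\chi\big(Kf'+J(f,f)-\mu(f)\bar f\big)-v\cdot\nabla\bar f.
\end{equation}
We apply \eqref{energy}. On $E$ we discard $\chi\nu_Ff'^2\ge0$, and the other collision terms contribute at most $Cz^3$ by Lemma \ref{gain}. On $E^c$ the collision terms add up to
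\[
-\la Lf,f\ra+\la\N(f),f^\perp\ra\le-c_0|f^\perp|_\nu^2+Cz\,(z+|f^\perp|_\nu)|f^\perp|_\nu\le-\tfrac{c_0}2|f^\perp|_\nu^2+Cz^4.
\]
Moreover, $\la v\cdot\nabla\bar f,f'\ra=p\dv\bar u+O(|\nabla\bar y|\,|f^\perp|_Z)$, and $\int_E|f^\perp|_Z^2\ls I$. Young's inequality gives \eqref{A1}.

For \eqref{A2} we use Lemma \ref{transport} with $j=0$. Let $q_1$ be the right side of \eqref{fprime} restricted to $E$. Then $|q_1|_{Z'}\ls1_Ez^2$, so $\|q_1\|_{L^{3/2}Z'}\ls I^{2/3}\le I^{1/2}$. On $E^c$ we write $Kf'=\nu Pf'+Kf^\perp$. The $L^3$ part of $\nu Pf'$ is $q_3$, and all remaining terms form $q_2$. Apart from the $L^2$ part of $\nu Pf'$, these terms are bounded in $L^2_{1/\nu}$ by $C(|f^\perp|_\nu+z^2+|\bar y|^2+|\nabla\bar y|)$. We conclude with \eqref{A1}.
\end{proof}

\begin{prop}\label{small}
There are $\delta_1,C_0>0$ such that, for every $\e>0$, every cut-off solution in $\Omega$ with $\|f\|_{L^3Z}\le\delta_1\e$ satisfies $\|f\|_{L^3Z}+\|f\|_+\le C_0\|g\|_-$.
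\end{prop}

\begin{proof}
Rescale to $D$, and let $N=\|f\|_{L^3Z}\le\delta_1$. Proposition \ref{apriori} with $\bar f=0$ applies, with $\mathcal E\le\|g\|_-+N^{3/2}$. In Lemma \ref{macro} we have $h=\chi\N(f)+(1-\chi)Lf$, so $Ph=0$ and $m(h)\ls z^2$. Together with \eqref{A1}, this gives $\|Pf\|_{L^2+L^3}\ls\mathcal E+N^2$. By \eqref{A1} and \eqref{A2}, $N+\|f\|_+\ls\|g\|_-+N^{3/2}$. The last term is absorbed when $\delta_1$ is small.
\end{proof}

\section{Existence by deforming the Knudsen number}\label{S4}

In this section $\e$ and $g$ are fixed, with $F_b\ge0$ and $\|g\|_-<\infty$, and constants may depend on them. Put $\mathcal K(f)=Kf+J(f,f)$, $H=L^2(|v|\,dv)$, and
\[
\|f\|_*=\|f\|_{L^3Z}+\|f\|_{L^2H}+\|\nu^{-1}v\cdot\nabla f\|_{L^{3/2}Z}.
\]

\begin{lem}\label{compact}
Let $\|f_j\|_*$ be bounded. Along a subsequence, $f_j$ converges weakly to some $f$, and for almost every $x$ the following holds: $\mathcal K(f_j)\to\mathcal K(f)$ in $Z'$, $\int\lv F_j\,dv\to\int\lv F\,dv$, and $\nu_{F_j}\to\nu_F$ locally uniformly in $v$.
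\end{lem}

\begin{proof}
We claim that, as functions of $f(x,\cdot)$, these quantities are continuous on each ball of $H$ with its weak topology. This is clear for the last two. For the first it suffices, by polarization, to consider $J(f,f)$. The part of $f$ outside a large annulus $\{1/r\le|v|\le r\}$ is small in $Z$, uniformly on the ball. By \eqref{J1}, we may therefore assume that $f$ is supported in the annulus. The smoothing theorem for the gain term \cite{Lions,BD} states that $Q^+$ maps functions that are bounded in $L^2$, with a fixed compact support, into a bounded subset of $H^1$. Hence $J(f,f)$ ranges over a precompact subset of $Z'$. Its weak limits are identified by testing, because $f_j\otimes f_j\rightharpoonup f\otimes f$ in $L^2$ when $f_j\rightharpoonup f$. The claim follows.

A closed ball of $H$ is weakly compact, and its weak topology is metrized by countably many functionals $\la\cdot,\xi\ra$ with $\xi\in C_c^\infty(\R^3\setminus\{0\})$. So the continuity is uniform. Both $f_j$ and $v\cdot\nabla f_j$ are bounded in $L^{3/2}_{\rm loc}$ away from $v=0$. By the averaging lemma \cite{GLPS}, $\la f_j,\xi\ra\to\la f,\xi\ra$ in measure on $\Omega$. The set where $|f_j|_H+|f|_H>r$ has measure $O(r^{-2})$. Thus the three quantities converge in measure, and almost everywhere along a subsequence.
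\end{proof}

For $C_*\ge0$ and $0\le s\le1$, define
\[
\mathcal D(s,f)=s\,\big\|(\e^{-1}|f|_Z-C_*)_+\big\|_{L^3(\Omega)}.
\]

\begin{prop}\label{alt}
Let $\delta_*>0$. Suppose that for no $s\in(0,1)$ is there a cut-off solution with Knudsen number $\e/s$, data $g$, and $\delta_*/2<\mathcal D(s,f)<\delta_*$. Then \eqref{BE} has a solution with $\mathcal D(1,f)\le\delta_*/2$.
\end{prop}

\begin{proof}
Following the idea of \cite{DL}, we damp the collisions where they are intense. For $F\ge0$ let
\[
\chi_k(f)=k\Big/\max\Big(k,\ |\mathcal K(f)|_{Z'}+\int\lv F\,dv\Big).
\]
For large $k$, $\chi_k(f)=1$ wherever $|f|_Z\le1$. Let $\tilde f=T_sf$ solve
\[
v\cdot\nabla\tilde f+\frac s\e\chi_k(f)\nu_F\tilde f=\frac s\e\chi_k(f)\mathcal K(f),\qquad\tilde f|_{\Gamma_-}=g.
\]
Since $\nu_FM+\sqrt M\mathcal K(f)=Q^+(F,F)\ge0$, we have $M+\sqrt M\tilde f\ge0$. Also
\begin{equation}\label{dom}
|\tilde f|\le g^\sharp+\e^{-1}\X\big(\chi_k\mathcal K(f)\big),\qquad|\chi_k\mathcal K(f)|_{Z'}\le k,\qquad\chi_k\nu_F\le Ck\nu.
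\end{equation}
Free functions satisfy $\|\Phi\|_{L^2H}^2\le\operatorname{diam}(\Omega)[\Phi]_2^2$. So Lemma \ref{xray} and \eqref{elem} give $\|\tilde f\|_*\le C_k$. Hence $T_s$ maps the closed convex set $\mathcal C=\{F\ge0,\ \|f\|_*\le C_k\}\subset L^3Z$ into itself.

Take $s_j\to s$ and $f_j\in\mathcal C$, and pass to the subsequence of Lemma \ref{compact}. The sources converge in $L^{3/2}Z'$, by bounded convergence. The damping coefficients converge in $L^1_{\rm loc}$, hence in $L^1$ on almost every segment along a further subsequence. The effect of the change of source tends to zero in $L^3Z$ by Lemma \ref{xray}. The effect of the change of damping tends to zero almost everywhere and is dominated as in \eqref{dom}. Thus $T_{s_j}f_j\to T_sf$ in $L^3Z$, and $T$ is continuous and compact on $[0,1]\times\mathcal C$.

Let $\zeta$ equal $1$ on $[0,\delta_*/2]$, equal $0$ on $[\delta_*,\infty)$, and be affine in between. By Schauder's theorem, $(s,f)\mapsto(\zeta(\mathcal D(s,f)),T_sf)$ has a fixed point. The value $s=0$ is impossible because $\mathcal D(0,f)=0$, and $0<s<1$ is excluded by assumption. We obtain a cut-off solution $f_k$ with Knudsen number $\e$ and $\mathcal D(1,f_k)\le\delta_*/2$.

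Now $f_k$ is bounded in $L^3Z$ independently of $k$. By \eqref{J1} and the first inequality of \eqref{dom}, so is $\|f_k\|_*$. Apply Lemma \ref{compact} again. Then $\chi_k(f_k)\to1$ almost everywhere. For $v$ in any compact annulus, $\chi_k\mathcal K(f_k)\to\mathcal K(f)$ in $L^1_{x,v}$, $\chi_k\nu_{F_k}\to\nu_F$ in $L^2_{x,v}$, and $f_k\rightharpoonup f$ in $L^2_{x,v}$. The integral over the backward segment is a bounded operator on $L^1_{x,v}$ there, so $f$ satisfies \eqref{mild}. The conditions $F\ge0$ and $\mathcal D(1,f)\le\delta_*/2$ are closed and convex, and pass to the weak limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(i)}]
Take $C_*=0$, $\delta_*=\delta_1$, and $\delta_0\le\delta_1/(2C_0)$. Consider a cut-off solution with Knudsen number $\e/s$ and $\mathcal D(s,f)<\delta_1$. Proposition \ref{small} gives $\mathcal D(s,f)\le C_0s\|g\|_-/\e\le\delta_1/2$. Therefore Proposition \ref{alt} yields a solution, and Proposition \ref{small} yields the estimate.
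\end{proof}

\section{Stability with respect to the boundary data}\label{S5}

The difference of two loss terms cannot be estimated in the energy norm. In the spirit of Caflisch's decomposition \cite{Caf2}, we split off its rough part and measure it in $L^{4/3}$ on the space of trajectories.

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}]
We rescale to $D$, where $\|f_i\|_{L^3Z}$ and $\|wg_2\|_-$ are at most a small number $\delta$. Put
\[
d=f_1-f_2,\quad z=|f_1|_Z+|f_2|_Z,\quad E=\{z>\eta\},\quad\sigma=\nu_{F_1},\quad\gamma=\|g_1-g_2\|_-.
\]
Then $|E|\ls\delta^3$, and \eqref{A1} gives $\|f_2^\perp\|_{L^2(E^c;L^2_\nu)}\ls\delta$. Apply Lemma \ref{transport} to $f_2$ with $j=1$, $q_1=J(f_2,f_2)+1_EKf_2$, $q_2=Kf_2^\perp$, and $q_3=\nu Pf_2$. We get
\begin{equation}\label{f2}
|f_2|\le\Phi+b,\qquad[w\Phi]_2+\|\lv^2b\|_{L^3_{x,v}}\ls\delta.
\end{equation}
With $Gd=J(d,f_1+f_2)+1_EKd$, the difference solves
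\[
v\cdot\nabla d+\sigma d=Gd+1_{E^c}Kd-\mu(d)f_2.
\]
By Lemma \ref{gain}, for any function $h$,
\begin{equation}\label{G}
|Gh|_{Z'}\ls z|h|_Z,\qquad\|\lv^{-1}w^2Gh\|_{L^{3/2}_v}\ls z|h|_Y.
\end{equation}
Let $\lambda=\|m(d)\|_{L^2+L^3}$, which we may assume positive, and let $E'=E\cup\{m(d)>\lambda\}$. The functions $m'=1_{E'}m(d)$ and $m''=m(d)-m'$ satisfy
\[
\|m'\|_{L^2}+\|m''\|_{L^3}+\|m''\|_{L^\infty}\ls\lambda.
\]

\emph{The rough part.} Let $k=1_{E'}\mu(d)f_2$ and $\varrho=\lv^{-1}w^{1/2}$. Since $|k|\ls\nu m'(\Phi+b)$, \eqref{X2} and \eqref{f2} give
\[
[\varrho\X k]_{4/3}\ls[w^{-1/2}\X m']_4\,[w\Phi]_2+\|m'\,wb\|_{L^{6/5}L^{3/2}}\ls\delta\lambda.
\]
By \eqref{X1}, $\|Sq\|_{L^2Y}\ls[\varrho\X q]_{4/3}$. By \eqref{X2} and \eqref{G}, $[\varrho\X Gh]_{4/3}\ls\delta\|h\|_{L^2Y}$. Hence $SG$ has norm $O(\delta)$ on $L^2Y$, and likewise on $L^3Z$. The function $Sk$ also lies in $L^3Z$. Indeed, $|k|\le(\sigma+\nu_{F_2})|f_2|$, and both $|f_2|$ and the integral of $\nu_{F_2}|f_2|$ over a segment are at most $g_2^\sharp+\X\mathcal K(f_2)$. A Neumann series thus defines $d_1=S(Gd_1-k)\in L^2Y\cap L^3Z$, and
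\[
\|d_1\|_{L^2Y}+[\Psi]_{4/3}\ls\delta\lambda,\qquad\text{where }\Psi=\varrho\X(Gd_1-k).
\]
On each line, $\Psi$ bounds $\varrho|d_1|$, the integral $\int\sigma\varrho|d_1|\,dt$, and the sum of the values of $\varrho|d_1|$ at the exit points. H\"older's inequality in $v$ then gives
\begin{equation}\label{d1}
\|d_1\|_{L^2Y}+\|m(d_1)\|_{L^{4/3}(E^c)}+\|m(v\cdot\n\,d_1)\|_{L^{4/3}(\partial D)}\ls\delta\lambda.
\end{equation}

\emph{The remaining part.} Let $d_2=d-d_1$ and $N=\|d_2\|_{L^3Z}<\infty$. From $\lambda\ls\delta\lambda+N$ we get $\lambda\ls N$. The function $d_2$ has data $g_1-g_2$ and solves
\[
v\cdot\nabla d_2+\sigma d_2=Gd_2+1_{E^c}(Kd_2+r),\qquad r=Kd_1-1_{D\setminus E'}\mu(d)f_2.
\]
On $E^c$ we have $|r|_{1/\nu}\ls|d_1|_Y+m''(|f_2^\perp|_\nu+z)$ and $|Pr|_\nu\ls m(d_1)+m''z$. By \eqref{d1} and interpolation,
\[
\|r\|_{L^2(E^c;L^2_{1/\nu})}+\|Pr\|_{L^{3/2}(E^c)}\ls\delta N.
\]
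Also on $E^c$,
\[
\la(\sigma-K)d_2,d_2\ra\ge c_0|d_2^\perp|_\nu^2-Cz|d_2|_\nu^2\ge\tfrac{c_0}2|d_2^\perp|_\nu^2-Cz|d_2|_Z^2.
\]
Therefore \eqref{energy} and \eqref{G} yield
\begin{equation}\label{d2}
\|d_2\|_++\|d_2^\perp\|_{L^2(E^c;L^2_\nu)}\ls\gamma+\sqrt\delta\,N.
\end{equation}

We apply Lemma \ref{macro} to the whole of $d$, for which $h=\N(f_1)-\N(f_2)$ and $Ph=0$. By Lemma \ref{gain}, $m(h)\ls z(|d_1|_Y+|d_2|_Z)$, which is $O(\delta N)$ in $L^{6/5}+L^{3/2}$. The other terms are controlled by \eqref{d1}, \eqref{d2}, and $\|d_2\|_{L^2(E;Z)}\le|E|^{1/6}N\ls\sqrt\delta N$. Subtracting $Pd_1$, we find
\[
\|Pd_2\|_{L^2+L^3}\ls\gamma+\sqrt\delta\,N.
\]
Now use Lemma \ref{transport} for $d_2$, with $j=0$, $q_1=Gd_2$, and $q_2+q_3=r+Kd_2^\perp+\nu Pd_2$. It gives $N\ls\gamma+\sqrt\delta N$, so $N\ls\gamma$.

Finally, $\|m(d)\|_{L^2(D)}\ls\delta\lambda+|D|^{1/6}N$ and $\lambda\le\|m(d)\|_{L^2(D)}$. Hence $\|m(d)\|_{L^2(D)}\ls R^{1/2}\gamma$, which is the assertion in the original variables. We decrease $\delta_0$ so that $\max(1,C_0)\delta_0\le\delta$.
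\end{proof}

\section{The fluid limit with data of any size}\label{S6}

The equation is critical, so $L^3$ norm could be lost by concentration as $\e\to0$. We show that the amount lost is either zero or larger than a fixed constant.

\begin{prop}\label{limit}
There is $\delta_2>0$, depending only on $\Omega$ and $\alpha$, with the following property. Let $g_0$ be as in Theorem \ref{fluid}, and let $C_*\ge0$. Let $\e_j\varphi_j$ be cut-off solutions with Knudsen numbers $\e_j\to0$, such that
\[
\|\varphi_j-g_0\|_-\to0,\qquad\|(|\varphi_j|_Z-C_*)_+\|_{L^3}\le\delta_2.
\]
Then a subsequence converges in $L^3Z$ to $(u\cdot v+\theta\frac{|v|^2-5}2)\sqrt M$, where $(u,\theta)$ is a very weak solution of \eqref{NSF}.
\end{prop}

\begin{proof}
Let $z_j=|\varphi_j|_Z$. After rescaling to $\Omega/\e_j$, the quantity $I$ becomes $I_j=\int_\Omega\min(z_j^3,\e_jz_j^4)\le8\delta_2^3+o(1)$. So Proposition \ref{apriori} applies if $\delta_2$ is small. With $\bar f=0$ it shows that $\|\varphi_j\|_+$ is bounded and that $\|\varphi_j^\perp\|_{L^2Z}=O(\sqrt{\e_j})$. In the original variables, \eqref{dual} holds for $\varphi_j$ on $\Omega$ with
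\[
h_j=\chi_j\N(\varphi_j)+\e_j^{-1}(1-\chi_j)L\varphi_j,\qquad m(h_j)\ls z_j^2.
\]

Pass to a subsequence with $P\varphi_j\rightharpoonup\varphi_0$ in $L^3$. In \eqref{dual}, take for $\psi$ the coefficients of $P\varphi_j-\varphi_0$. They tend weakly to zero in $L^2$. The corresponding $\mathcal Y$ tend to zero weakly in $H^1$, hence strongly in $L^3(\Omega)$ and in $L^2(\partial\Omega)$. The right side of \eqref{dual} therefore tends to zero, and it follows that $\varphi_j\to\varphi_0$ in $L^2Z$. The momentum law $\nabla p_j+\dv\la A,\varphi_j^\perp\ra=0$ shows that the pressure $p_0$ of $\varphi_0$ is constant.

Let $e_j=|\varphi_j-\varphi_0|_Z$ and $z_0=|\varphi_0|_Z$. We may assume that $X=\lim\|e_j\|_{L^3}$ exists. Since $e_j\le(z_j-C_*)_++\min(e_j,C_*+z_0)$, dominated convergence gives $X\le\delta_2$. From $z_j\le2\max(e_j,z_0)$ we get $\limsup I_j\le8X^3$. Also
\[
m(h_j-\N(\varphi_0))\ls e_j^2+e_jz_0+z_j^2\,1_{\{\e_jz_j>1\}},
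\]
and $e_jz_0\to0$ in $L^{3/2}$ because $e_j^{3/2}\rightharpoonup0$ in $L^2$. Thus
\begin{equation}\label{hj}
\limsup\|m(h_j-\N(\varphi_0))\|_{L^{3/2}}\ls X^2.
\end{equation}

By \eqref{stokes}, we can define $\varphi_*\in L^3(\Omega;\ker L)$ through its coefficients by
\begin{equation}\label{star}
\int_\Omega(u_*,\theta_*,p_*)\cdot\psi=\int_\Omega\la\N(\varphi_0),\phi\ra-\int_{\partial\Omega}\la v\cdot\n\,g_0,\phi\ra.
\end{equation}
The term $V\cdot v\sqrt M$ of $\phi$ contributes nothing, so $p_*=0$. Given $\tau>0$, choose $(\bar u,\bar\theta)\in C^1(\overline\Omega)$ within $\tau$ of $(u_*,\theta_*)$ in $L^3(\Omega)$ and within $\tau$ of $(u_b,\theta_b)$ in $L^2(\partial\Omega)$. Let $\bar\varphi$ be the corresponding element of $\ker L$, and apply Proposition \ref{apriori} with $\bar f=\e_j\bar\varphi(\e_jx,v)$. The third and fourth terms of $\mathcal E^2$ are $O(\e_j)$. The fifth is $|\int_\Omega p_j\dv\bar u|$, which tends to $|p_0\int_{\partial\Omega}(\bar u-u_b)\cdot\n|$. So
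\[
\limsup\mathcal E^2\ls X^3+\tau^2+|p_0|\tau.
\]

Subtract \eqref{star} from \eqref{dual}, both rescaled to $\Omega/\e_j$. By \eqref{A1}, \eqref{stokes}, and \eqref{hj}, the last term of \eqref{A2} is at most $C(\mathcal E+X^2+\tau)+o(1)$. We use \eqref{A2} and then let $\tau\to0$. This gives
\[
\limsup\|\varphi_j-\varphi_*\|_{L^3Z}\le CX^{3/2},
\]
with $C$ independent of $g_0$ and $C_*$. By weak lower semicontinuity, $\|\varphi_0-\varphi_*\|_{L^3Z}$ has the same bound. Hence $X\le2CX^{3/2}$. If $\delta_2$ is small, this forces $X=0$ and $\varphi_0=\varphi_*$.

It remains to evaluate \eqref{star}. From $\N(\varphi_0)=\frac12L(\varphi_0^2/\sqrt M)$ we get $\la\N(\varphi_0),\phi\ra=u\otimes u:\nabla U+\frac52\theta u\cdot\nabla\Theta$. On $\partial\Omega$ we have $U=0$ and $\n\cdot\partial_\n U=\dv U=0$, so \eqref{burnett} gives
\[
\la v\cdot\n\,g_0,\phi\ra=u_b\cdot(\mu_0\partial_\n U-\Pi\n)+\kappa_0\theta_b\partial_\n\Theta.
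\]
This proves \eqref{veryweak} when $\psi\in L^2$. The general case follows by density and, for constant $\Pi$, by the flux condition.
\end{proof}

We also need Leray's a priori bound in a form suited to $L^2$ data. The argument is that of \cite{MP,Kim}, and we include it for completeness.

\begin{lem}\label{leray}
Let $y_b=(u_b,\theta_b)$ be as in Theorem \ref{fluid}. Consider all $y=(u,\theta)$ such that, for some $s\in(0,1]$, $sy$ is a very weak solution of \eqref{NSF} with data $sy_b$. The functions $|y|^3$ are uniformly integrable.
\end{lem}

\begin{proof}
The equations read $y=\mathcal Hy_b+s\mathcal S(u\otimes y)$, where $\mathcal H$ and $\mathcal S$ solve the linear Stokes and Laplace problems. By \eqref{stokes} and the usual weak theory, $\mathcal H$ maps data with zero flux from $L^2(\partial\Omega)$ to $L^3$ and from $H^{1/2}(\partial\Omega)$ to $H^1$. Likewise $\mathcal S$ maps $L^{3/2}$ to $L^3$ and $L^2$ to $H_0^1$.

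For small $\tau>0$, write $y_b=y_b'+y_b''$ with $\|y_b'\|_{L^2}\le\tau$ and $y_b''\in H^{1/2}$, both having zero flux through each component. The contraction principle gives a solution $y'=(u',\theta')$ with data $y_b'$ and $\|y'\|_{L^3}\ls\tau$. The difference $y''=(u'',\theta'')=y-y'$ solves
\[
y''=\mathcal Hy_b''+s\mathcal S(u\otimes y''+u''\otimes y').
\]
Split $u$ into a bounded part and a part that is small in $L^3$. The bounded part contributes a term in $H^1$. The other terms in $\mathcal S$ define a contraction on both $L^3$ and $H^1$. Hence $y''\in H^1$.

By the Leray--Hopf lemma \cite[Section IX.4]{Galdi}, $u_b''$ has a solenoidal extension $W\in H^1$ such that $|\int(\xi\cdot\nabla\xi)\cdot W|\le\tau\|\nabla\xi\|_{L^2}^2$ for all solenoidal $\xi\in H^1_0$. We test with $\xi=u''-W$. Since $u\in L^3$ is solenoidal, $\int(u\cdot\nabla\xi)\cdot\xi=0$. Writing $u=u'+W+\xi$ in the other terms, we obtain
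\[
\mu_0\|\nabla\xi\|_{L^2}^2\le C\tau\|\nabla\xi\|_{L^2}^2+C_\tau\|\nabla\xi\|_{L^2}.
\]
So $\|u''\|_{H^1}\le C_\tau$. Testing the second equation with $\theta''$ minus a fixed extension of $\theta''_b$ then gives $\|\theta''\|_{H^1}\le C_\tau$. Thus every $y$ is the sum of a function of size $O(\tau)$ in $L^3$ and a function bounded by $C_\tau$ in $L^6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fluid}]
Let $\delta_*=\min(\delta_1/2,\delta_2)$. By Lemma \ref{leray}, we can choose $C_*$ so that
\begin{equation}\label{Cstar}
\big\|\big(\big|(u\cdot v+\theta\tfrac{|v|^2-5}2)\sqrt M\big|_Z-C_*\big)_+\big\|_{L^3}<\delta_*/2
\end{equation}
for all $(u,\theta)$ in that lemma. We claim that the hypothesis of Proposition \ref{alt} holds for small $\e$. If not, there are $\e_j\to0$, $s_j\to s\in[0,1]$, and cut-off solutions $\e_j\varphi_j$ with Knudsen numbers $\e_j/s_j$, such that
\[
\delta_*/2<s_j\|(|\varphi_j|_Z-C_*)_+\|_{L^3}<\delta_*.
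\]
If $s=0$, then $s_j\|\varphi_j\|_{L^3Z}\le\delta_1$ for large $j$. Proposition \ref{small} shows that $\varphi_j$ is bounded in $L^3Z$, which contradicts the lower bound. If $s>0$, Proposition \ref{limit} applies to $s_j\varphi_j$, with data $sg_0$. A subsequence of $\varphi_j$ then converges in $L^3Z$ to a function satisfying \eqref{Cstar}, which is again a contradiction.

Proposition \ref{alt} now provides solutions with $\|(|\varphi_\e|_Z-C_*)_+\|_{L^3}\le\delta_*/2$. Their convergence follows from Proposition \ref{limit}.
\end{proof}

\section{Gaining of boundedness}\label{S7}

One step is needed to leave the critical space. After it, we convert an estimate in velocity into a convolution in space, as in \cite[Section 5]{Chen}. Constants here may depend on $F$ and $\e$.

\begin{proof}[Proof of Theorem \ref{bounded}]
Fix $0<\beta<\frac12$ and let $\varphi=F/M^\beta\in L^3Z$. Discarding the loss term,
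\begin{equation}\label{sub}
0\le\varphi\le CM^{1/2-\beta}+\e^{-1}\X J_\beta(\varphi,\varphi)\quad\text{in }\Omega\times\R^3.
\end{equation}
Write $\varphi=\varphi'+\varphi''$ with nonnegative terms, where $\varphi'$ is small in $L^3Z$ and $\varphi''$ is bounded with bounded support. For $h\ge0$ put $\mathcal Th=\e^{-1}\X J_\beta(h,\varphi')$. Lemma \ref{xray} with $p=2$ and \eqref{J1} show that $\mathcal T$ has norm at most $\frac12$ on $L^3Z$. Lemma \ref{xray} with $p=\frac83$ and \eqref{J3} give
\[
\|\X J_\beta(h,h')\|_{L^4L^2}\ls\|w^2J_\beta(h,h')\|_{L^{12/7}L^6}\ls\|h\|_{L^4L^2}\|h'\|_{L^3Z}.
\]
So $\mathcal T$ also has norm at most $\frac12$ on $L^4L^2$. Moreover, \eqref{sub} reads $\varphi\le h_0+\mathcal T\varphi$, where $h_0=CM^{1/2-\beta}+\e^{-1}\X J_\beta(\varphi'',\varphi)\in L^4L^2$. Iterating, we get $\varphi\le\sum_i\mathcal T^ih_0\in L^4L^2$.

Thus $a_\beta(x)=\|F(x,\cdot)/M^\beta\|_{L^2_v}^2$ belongs to $L^2(\Omega)$ for every $\beta<\frac12$. Extend it by zero, and let $R_0$ be the diameter of $\Omega$. By \eqref{J4},
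\begin{equation}\label{pt}
Q^+(F,F)\le Ca_\beta M^\beta,\qquad F\le C\sqrt M+\frac{CM^\beta}{|v|}\int_0^{R_0}a_\beta\Big(x-t\frac v{|v|}\Big)dt.
\end{equation}
For $\beta'<\beta$, the Cauchy--Schwarz inequality with the weight $t^{3/4}$ gives
\[
a_{\beta'}(x)\le C+C\int_{S^2}\int_0^{R_0}a_\beta(x-t\omega)^2\,t^{3/4}\,dt\,d\omega=C+C\int_\Omega\frac{a_\beta(y)^2}{|x-y|^{5/4}}\,dy.
\]
The kernel lies in $L^{9/4}_{\rm loc}$. By Young's inequality, $a_\beta$ belongs successively to $L^{9/4}$, $L^3$, $L^9$, and $L^\infty$, for every $\beta<\frac12$. The first assertion now follows from \eqref{pt}.

In particular, $\nu_F\le C\nu$. If $F_b\ge c$ for $1\le|v|\le2$, then $F\ge c'>0$ for these velocities, and so $\nu_F\ge c''>0$ everywhere. Keeping this damping in the integral equation, we obtain $F\le C\sqrt M+\sup_xQ^+(F,F)/c''\le C_\beta M^\beta$.
\end{proof}

\end{document}
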